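\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypo}[theorem]{Hypothesis}
\numberwithin{equation}{theorem}

\newcommand\AAA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\calO{\mathcal{O}}
\newcommand\ida{\mathfrak{a}}
\newcommand\idd{\mathfrak{d}}
\newcommand\idm{\mathfrak{m}}
\newcommand\dual{\vee}
\newcommand\del{\partial}
\newcommand\vt{\vartheta}
\newcommand\vtbar{\overline{\vartheta}}

\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
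\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Functions without critical points on $p$-adic Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every smooth quasi-Stein rigid analytic space over $\CC_p$ of
pure dimension at least $3$ carries an analytic function without critical
points. One can also prescribe a discrete critical set and approximate a given
function. This is the $p$-adic counterpart of the theorems of
Gunning--Narasimhan and Forstneri\v{c}. We also show that a smooth affine
variety of dimension at least $3$, over an algebraically closed field of
characteristic $p \geq 5$, admits a smooth morphism to the affine line if and
only if the top Chern class of its cotangent bundle vanishes. The proofs cancel
critical points along curves, using $p^\nu$-th powers as cutoff functions.
\end{abstract}

\tableofcontents

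\section{Introduction}

\subsection{Noncritical functions: an overview}

This paper constructs \emph{noncritical} functions, that is, functions whose
differential vanishes nowhere, in nonarchimedean analytic geometry and in
algebraic geometry of positive characteristic.

Gunning and Narasimhan \cite{gn} proved in 1967 that every open Riemann surface
carries a noncritical holomorphic function. The corresponding question for Stein
manifolds of higher dimension, recorded in \cite[p.~70]{gromov}, remained open
until Forstneri\v{c} \cite{for1} answered it affirmatively in 2003. The
difficulty lies in the requirement of exactness. A nowhere vanishing $1$-form is
supplied by the theory of vector bundles, but the operations of that theory, such
as multiplying a form by a function, do not preserve closed forms.

Stein spaces have a rigid analytic counterpart, due to Kiehl \cite{kiehl}, and
the same question can be asked for them. For curves the answer is negative
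(Remark~\ref{rem:curve}). We show that over $\CC_p$, the answer is positive in
every dimension from $3$ on.

\subsection{The main results}

A rigid analytic space $Y$ is \emph{quasi-Stein} if it has an admissible covering
by affinoids $Y_0 \subseteq Y_1 \subseteq \cdots$ such that each map
$\calO(Y_{j+1}) \to \calO(Y_j)$ has dense image. We allow $Y_0$ to be empty.
Examples include affinoids, analytifications of affine varieties, and Drinfeld's
symmetric spaces. A function is \emph{Morse} if all of its critical points are
nondegenerate. The prime $p$ is arbitrary in the first three theorems.

\begin{theorem} \label{thm:stein}
Let $Y$ be a smooth quasi-Stein space over $\CC_p$ of pure dimension $n \geq 3$.
Then there exists $f \in \calO(Y)$ such that $df$ vanishes nowhere.
\end{theorem}

\begin{theorem}[Approximation and prescribed critical points] \label{thm:runge}
With $Y$ as in Theorem~\ref{thm:stein} and the $Y_j$ as above, let $D$ be a set
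of points of $Y$ meeting each $Y_j$ in a finite set. Let $f_0$ be a Morse
function on $Y_0$ with critical set $D \cap Y_0$. Then $f_0$ is a uniform limit
on $Y_0$ of Morse functions on $Y$ with critical set $D$.
\end{theorem}

Over other ground fields, we show that the evident necessary condition is
sufficient.

\begin{theorem} \label{thm:affinoid}
Let $k$ be an algebraically closed complete nonarchimedean extension of $\QQ_p$,
and let $Y$ be a smooth $k$-affinoid space of pure dimension $n \geq 3$. Then $Y$
carries a noncritical function if and only if it carries a nowhere vanishing
$1$-form.
\end{theorem}

\begin{theorem} \label{thm:charp}
Let $k$ be an algebraically closed field of characteristic $p \geq 5$, and let
$X$ be a smooth connected affine $k$-scheme of dimension $n \geq 3$. The
following conditions are equivalent.
\begin{enumerate}
\item[(a)] There is a smooth morphism $X \to \AAA^1_k$.
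\item[(b)] There is a nowhere vanishing $1$-form on $X$.
\item[(c)] The class $c_n(\Omega^1_X) \in \CH_0(X)$ is zero.
\end{enumerate}
\end{theorem}

\subsection{Previously known results}

We know of no earlier treatment of these questions for rigid spaces of higher
dimension. The closest results are the following.
\begin{itemize}
\item
The complex analogues of Theorems~\ref{thm:stein} and~\ref{thm:runge} hold in all
dimensions, by Forstneri\v{c} \cite[Theorem~2.1, Corollary~2.2]{for1}. He later
extended them to singular Stein spaces \cite{for2}.
\item
A once-punctured compact Riemann surface of positive genus has no noncritical
algebraic function, but it has a noncritical holomorphic function of finite
order; see Forstneri\v{c} and Ohsawa \cite{fo}.
\item
In characteristic $p$, Abhyankar's device \cite{abh} of adding $p$-th powers
moves the branch locus of a map to infinity. Kedlaya \cite{ked} showed that every
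geometrically reduced projective variety has a dense open subset which is finite
\'etale over affine space. That subset is an output of the construction, whereas
in Theorem~\ref{thm:charp} no points may be removed.
\item
The equivalence of (b) and (c) in Theorem~\ref{thm:charp} is Murthy's splitting
theorem \cite{murthy}. Our contribution is the implication from (b) to (a).
\end{itemize}

\subsection{Approaches to removing critical points}

Gunning and Narasimhan multiply a $1$-form by an exponential in order to kill its
periods. Forstneri\v{c} composes with Fatou--Bieberbach maps and patches across
convex bumps. Neither method carries over: the $p$-adic exponential has a finite
radius of convergence, and one cannot pass from an affinoid to a larger one by
attaching convex sets. We retain from \cite{for1} only the scheme of successive
approximation along an exhaustion.

Our substitute is the function $b^q$, for $q$ a large power of $p$. It is close
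to $1$ where $b$ is close to $1$, and close to $0$ where $|b| < 1$. On the other
hand, its logarithmic derivative $q\, db/b$ is small away from the zeros of $b$,
because $q$ is $p$-adically small. Thus $b^q$ serves as a cutoff function whose
derivative can nearly be ignored. In characteristic $p$ the derivative is exactly
zero, a fact exploited in \cite{abh}, \cite{ked}, and Poonen's Bertini theorem
\cite{poonen}.

Passing from $f$ to $f + b^q u$ therefore changes $df$ almost purely in the
direction of $du$. Critical points can then appear or disappear only near the
locus where $df$ and $du$ are proportional, which is typically a curve. Changing
one direction at a time in this way is an idea from Gromov's methods of convex
integration and removal of singularities \cite{gromov}. The main work is to
arrange that a prescribed curve is a connected component of this locus. The
curves we need over $\CC_p$ come from Murthy's theorem on complete intersections.

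\subsection{Structure of the paper}

In Chapter~\ref{sec:prelim}, we prove the basic estimate for $b^q$ and collect
some facts about affinoids and zero-cycles. In Chapter~\ref{sec:escape}, we
define escape curves, along which critical points are to be cancelled, and obtain
one from any nowhere vanishing $1$-form. In Chapter~\ref{sec:cancel}, we prove
the cancellation theorem. In Chapter~\ref{sec:cp}, we show that over $\CC_p$ the
critical points on an affinoid can be removed one at a time. The theorems above
are deduced in Chapter~\ref{sec:final}.

\subsection{Further remarks}

\begin{remark} \label{rem:curve}
Theorem~\ref{thm:stein} fails for $n=1$. Let $E$ be an elliptic curve over
$\CC_p$ with invariant differential $\omega$, and suppose that $f$ is noncritical
on $(E \setminus \{0\})^{\an}$. A unit on a punctured disc is meromorphic at the
puncture, so the unit $df/\omega$ is a rational function on $E$ with divisor
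supported at $0$. Hence it is constant. The Laurent series of $f$ at $0$ then has
no polar part, so $f$ is constant, a contradiction.
\end{remark}

We do not settle the case $n=2$ of any of the theorems, nor
Theorem~\ref{thm:charp} in characteristics $0$, $2$ and $3$. The hypothesis
$n \geq 3$ is used in Section~\ref{subsec:exactp}, Lemma~\ref{lem:local} and
Proposition~\ref{prop:remove}.

\section{Preliminaries}
\label{sec:prelim}

\begingroup
\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\setcounter{theorem}{0}
\begin{hypo} \label{hypo:main}
From now on, $k$ is an algebraically closed field with an absolute value, of one
of the following two kinds.
\begin{enumerate}
\item[(A)] The field $k$ is a complete nonarchimedean extension of $\QQ_p$.
\item[(B)] The field $k$ has characteristic $p \geq 5$, and the absolute value is
trivial.
\end{enumerate}
We let $X = \Spec R$ be a smooth affine $k$-scheme of pure dimension $n \geq 3$.
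\end{hypo}
\endgroup

All points are $k$-points, and $\idm_x$ denotes the maximal ideal of a point $x$.
A \emph{general} element of a finite dimensional vector space is one lying in a
suitable dense Zariski open subset. In case (A), general elements can be taken
arbitrarily close to $0$.

\subsection{The basic estimate}

A subset $U$ of $X(k)$ is \emph{bounded} if every element of $R$ is bounded on
it. In case (B), all of $X(k)$ is bounded.

Fix finitely many vector fields generating the tangent bundle $T_X$. For a
differential form $\alpha$ at a point, let $|\alpha|$ be the largest absolute
value of $\alpha$ on tuples of these vector fields. Then
$|\alpha \wedge \beta| \leq |\alpha| |\beta|$. If $a \in R$ lies in the ideal of
the zero scheme of a form $\alpha$, then on any bounded set we have
$|a| \leq c|\alpha|$ for some constant $c$.

\begin{defn}
The \emph{polar scheme} $\Pi(\alpha,\beta)$ of two $1$-forms on $X$ is the zero
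scheme of $\alpha \wedge \beta$.
\end{defn}

\begin{lemma} \label{lem:estimate}
Let $\alpha,\beta$ be $1$-forms on $X$, and let $U$ be bounded. Let $a,b \in R$
be such that $ab$ lies in the ideal of $\Pi(\alpha,\beta)$. Then there is a
constant $c$ with the following property. If $q \geq 2$ is an integer, $x \in U$
satisfies $b(x) \neq 0$, and $\eta$ is a covector at $x$ such that
\[
\alpha + b^q \beta + b^{q-1} \eta = 0 \qquad \mbox{at $x$},
\]
then $|a(x)| \leq c|\eta|$.
\end{lemma}
\begin{proof}
Choose $c_0$ so that $|\alpha|, |\beta| \leq c_0$ and
$|ab| \leq c_0 |\alpha \wedge \beta|$ on $U$. Taking the wedge product of the
given equation with $\beta$ and with $\alpha$, we find that at $x$,
\[
\alpha \wedge \beta = -b^{q-1} \eta \wedge \beta = -b^{-1} \alpha \wedge \eta.
\]
Hence $|ab| \leq c_0^2 |\eta| \min\{|b|^{q-1}, |b|^{-1}\} \leq c_0^2 |\eta| |b|$.
\end{proof}

\subsection{Affinoids and their models}
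\label{subsec:models}

In this section we are in case (A). We use the following standard facts from
\cite{bgr}. Ideals of affinoid algebras are closed, and derivations of affinoid
algebras are continuous. The topology of a reduced affinoid algebra is defined by
the supremum norm.

\begin{defn}
A \emph{model} of a smooth affinoid $Y$ of pure dimension $n$ is a smooth closed
subscheme $X = \Spec R$ of some $\AAA^N$, of pure dimension $n$, together with an
identification of $Y$ with the intersection of $X^{\an}$ and the closed unit
polydisc.
\end{defn}

Models exist by Elkik's algebraization theorem
\cite[Th\'eor\`eme~7, Remarque~2(c)]{elkik}; see \cite[Theorem~3.1.3]{temkin} for
the present generality. The ring $R$ is dense in $\calO(Y)$, so every ideal
$\ida$ of $R$ is dense in $\ida\, \calO(Y)$. If $e \in R$ satisfies $|e-1| < 1$
on $Y$, then $\Spec R[e^{-1}]$, with $e^{-1}$ as an extra coordinate, is another
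model.

\begin{lemma} \label{lem:stable}
Let $f$ be a Morse function on a smooth affinoid $Y$, with critical set $D$. If
$f' \in \calO(Y)$ is sufficiently close to $f$ and $df'$ vanishes on $D$, then
$f'$ is Morse with critical set $D$.
\end{lemma}
\begin{proof}
Let $\del_1,\dots,\del_r$ generate the tangent bundle. The $\del_i f$ generate
the ideal of the reduced finite set $D$, and this ideal contains the $\del_i f'$.
By the open mapping theorem, $\del_i f' - \del_i f = \sum_j a_{ij} \del_j f$ with
all $a_{ij}$ small. Hence the $\del_i f'$ generate the same ideal.
\end{proof}

\begin{lemma} \label{lem:morse}
Let $X$ be a model of $Y$, and let $Y_0 \subseteq Y$ be an affinoid subdomain
such that $\calO(Y)$ is dense in $\calO(Y_0)$. Let $D \subset Y$ be finite, and
let $f_0 \in \calO(Y_0)$ be such that $df_0$ vanishes on $D \cap Y_0$. Then $f_0$
is a uniform limit on $Y_0$ of Morse functions $f \in R$ such that $df$ vanishes
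on $D$.
\end{lemma}
\begin{proof}
Let $\idd \subseteq R$ be the ideal of $D$. Choose $f^* \in R$ such that $df^*$
vanishes on $D$ and $f^* = f_0$ on $D \cap Y_0$. Then
$f_0 - f^* \in \idd^2 \calO(Y_0)$. Since $\idd^2$ is dense in this ideal, we may
take $f^*$ arbitrarily close to $f_0$.

Choose a finite dimensional subspace $V$ of $\idd^2$ which surjects onto
$R/\idm_x^3$ for all $x \notin D$, and onto $\idm_x^2/\idm_x^3$ for all
$x \in D$. For $f \in f^* + V$, having a degenerate critical point at $x$ is a
condition of codimension $n+1$ if $x \notin D$, and of codimension $1$ if
$x \in D$. So $f^* + v$ is Morse for general $v \in V$.
\end{proof}

\subsection{Zero-cycles on affine varieties}

We will need the following known results.

\begin{theorem} \label{thm:murthy}
Let $H$ be a smooth connected affine variety of dimension $m \geq 2$ over an
algebraically closed field.
\begin{enumerate}
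\item[(a)] The group $\CH_0(H)$ is torsion-free.
\item[(b)] If a reduced finite subscheme of $H$ has class zero in $\CH_0(H)$,
then its ideal is generated by $m$ elements.
\item[(c)] A vector bundle of rank $m$ on $H$ has a nowhere vanishing section if
and only if its top Chern class is zero in $\CH_0(H)$.
\end{enumerate}
\end{theorem}

Part (a) is a consequence of Rojtman's theorem; see \cite{bms} in characteristic
$0$ and \cite{krishna} in general. Parts (b) and (c) are due to Murthy
\cite[\S 3]{murthy}, the case of surfaces going back to Murthy and Swan
\cite{ms}.

\section{Escape curves}
\label{sec:escape}

\subsection{Definition}
\label{subsec:escapedef}

Let $C \subset X$ be a smooth closed curve, not necessarily connected, with ideal
$I$ and normal bundle $N$. Define the line bundle
\[
\Lambda = \det(N)^\dual \otimes \Omega^n_X|_C.
\]
For $\vt$ a nowhere vanishing section of $\Omega^1_X|_C$, write $\vtbar$ for its
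image in $\Omega^1_C$, and put $K = \ker(\vt) \subset T_X|_C$. Since $\vt$
identifies $\det(K)^\dual$ with $\Omega^n_X|_C$, any bilinear pairing
$N \times K \to \calO_C$ has a determinant which is a section of $\Lambda$.

Suppose that $f \in R$, that $g \in \calO(C)$ has only simple zeros, and that
$df|_C = g \vt$ as sections of $\Omega^1_X|_C$. The set $Z$ of zeros of $g$ is
then the set of critical points of $f$ on $C$. For $z \in Z$ and $\tau$ tangent
to $C$ at $z$, we have
\[
\Hess_z f(\tau, \cdot) = dg(\tau)\, \vt(z).
\]
Thus the Hessian induces a pairing $N_z \times K_z \to k$. We denote its
determinant by $\delta_z(f) \in \Lambda_z$. It depends only on $C$, $g$ and the
class of $f$ modulo $\idm_z^3$. It is nonzero if $z$ is a nondegenerate critical
point, because then $K_z$ is the orthogonal complement of $\tau$.

\begin{defn} \label{defn:escape}
The pair $(C,g)$ is an \emph{escape curve} for $f$ if the following conditions
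hold.
\begin{enumerate}
\item[(a)] The function $g$ has only simple zeros, and $df|_C = g\vt$ with $\vt$
nowhere vanishing.
\item[(b)] The forms $dg$ and $\vtbar$ on $C$ have finitely many zeros, and
$\vtbar$ is nonzero at each zero of $g$ or of $dg$. In case (B), the zeros of
$dg$ are simple.
\item[(c)] There is a nowhere vanishing section $\delta$ of $\Lambda$ such that
$\delta(z) = \delta_z(f)$ for all $z \in Z$.
\end{enumerate}
The escape curve is \emph{exact} if moreover $\vtbar = dh$ for some
$h \in \calO(C)$.
\end{defn}

The meaning of (c) comes from the following construction. Assume (a), let $\beta$
be a $1$-form on $X$ with $\beta|_C = \vt$, and let $\tilde{g} \in R$ lift $g$.
The form $\sigma = df - \tilde{g} \beta$ vanishes along $C$, so it has a well
defined derivative $\nabla_v \sigma \in \Omega^1_X|_C$ for $v \in N$. Put
\[
B_\beta(v,w) = (\nabla_v \sigma)(w) \qquad (v \in N, \ w \in K).
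\]
This does not depend on $\tilde{g}$, and at $z \in Z$ it is the Hessian pairing.

\begin{lemma} \label{lem:perfect}
The pairing $B_\beta$ is perfect if and only if $C$ is an open subscheme of
$\Pi(df,\beta)$.
\end{lemma}
\begin{proof}
Near $C$, the scheme $\Pi(df,\beta)$ is the zero scheme of the image of $\sigma$
in $\Omega^1_X/\calO_X \beta$. Locally it is therefore defined by $n-1$ elements
of $I$. These generate $I/I^2$ exactly when $B_\beta$ is perfect.
\end{proof}

\subsection{Escape curves from $1$-forms}

\begin{prop} \label{prop:generic}
If $X$ carries a nowhere vanishing $1$-form $\theta$, then some $f \in R$ admits
an escape curve containing all of its critical points.
\end{prop}
\begin{proof}
Let $f$ be a general element of a finite dimensional subspace of $R$ which
surjects onto $R/\idm_x^4$ for all $x$. By counting dimensions, a constructible
condition on $3$-jets which has codimension at least $n+1$ at every point is met
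by $f$ nowhere. One of codimension at least $n$ is met at only finitely many
points.

Put $C = \Pi(df,\theta)$, and define $g \in \calO(C)$ by $df|_C = g\, \theta|_C$;
thus $\vt = \theta|_C$. The graph of $g$ identifies $C$ with the zero scheme of
$df - \lambda \theta$ in $X \times \AAA^1$. For a point $x$ to lie on $C$ imposes
$n-1$ conditions on the first derivatives of $f$, and then $\lambda = g(x)$ is
determined. In local coordinates centered at $x$, write
$\theta = \sum \theta_i\, dx_i$, and put
\[
A = (\del_j \del_i f - \lambda\, \del_j \theta_i)_{i,j}(x).
\]
As the second derivatives of $f$ vary, $A$ runs through a translate of the space
of symmetric matrices. The tangent space of $C$ at $x$ consists of the pairs
$(v,\mu)$ with $Av = \mu\theta$. On such a pair, $dg$ takes the value $\mu$ and
$\vtbar$ takes the value $\theta(v)$.

For fixed $u \neq 0$, the equation $u^T A = 0$ imposes $n$ conditions on $A$. The
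lines in $\ker(\theta)$ form a family of dimension $n-2$. So the existence of a
nonzero $u \in \ker(\theta)$ with $u^T A = 0$ has total codimension at least
$n+1$, and never occurs. Hence the matrix $(A \mid \theta)$ always has rank $n$,
and $C$ is a smooth curve. By the same count, no nonzero $v \in \ker(\theta)$
satisfies $Av = 0$. That is, $dg$ and $\vtbar$ have no common zero.

The form $dg$ vanishes at $x$ exactly when $\det A = 0$. The form $\vtbar$
vanishes at $x$ exactly when the bilinear form $A$ is degenerate on
$\ker(\theta)$. Each of these is one further condition on $A$, so each occurs at
finitely many points, and at no point where also $\lambda = 0$.

Suppose that $dg$ vanishes at $x$, and let $v$ and $u$ span the right and left
kernels of $A$. Parametrize the graph of $g$ by
$t \mapsto (vt + yt^2 + \cdots,\ \lambda + \mu_2 t^2 + \cdots)$. Let $Q$ be the
quadratic term in the Taylor expansion of $(\del_i f - \lambda \theta_i)_i$. Then
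$Ay + Q(v) = \mu_2 \theta$. If the zero of $dg$ is not simple, then $\mu_2 = 0$,
and so $u^T Q(v) = 0$. Adding the cube of a linear form $\ell$ to $f$ changes
$u^T Q(v)$ by $3\ell(u)\ell(v)^2$. Thus $u^T Q(v) = 0$ is one further condition,
on the third derivatives of $f$, and never occurs.

We have verified (a) and (b) of Definition~\ref{defn:escape}. By
Lemma~\ref{lem:perfect}, (c) holds with $\delta = \det B_\theta$. Finally, every
critical point of $f$ lies on $\Pi(df,\theta)$.
\end{proof}

\section{Cancellation of critical points}
\label{sec:cancel}

\subsection{The cancellation theorem}

\begin{hypo} \label{hypo:cancel}
Throughout this chapter, $(C,g)$ is an escape curve for $f \in R$, and the
notation of Section~\ref{subsec:escapedef} is in force. We fix bounded sets
$U_0 \subseteq U$ and a number $\epsilon > 0$. We assume that there exists
$\chi \in R$ with $\chi|_C = 1$ and $\sup_{U_0} |\chi| < 1$. (If $U_0$ is empty,
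take $\chi = 1$.)
\end{hypo}

\begin{theorem} \label{thm:cancel}
There exists $F \in R$ whose critical points in $U$ are exactly the critical
points of $f$ in $U \setminus C$, such that $F \equiv f \pmod{\idm_x^3}$ at each
of these points $x$, and such that $|F-f| < \epsilon$ on $U_0$.
\end{theorem}

The proof has three steps. We first make the escape curve exact, without moving
any critical point in $U$. We then exhibit $C$ as an open and closed part of a
polar scheme $\Pi(df,dh)$. Finally, we replace $f$ by $h$ near $C$. The first
step is the following statement.

\begin{prop} \label{prop:exact}
There exists $f_1 \in R$ with the following properties.
\begin{enumerate}
\item[(i)] The functions $f_1$ and $f$ have the same critical points in $U$, and
$f_1 \equiv f \pmod{\idm_x^3}$ at every critical point $x$ of $f$.
\item[(ii)] We have $|f_1 - f| < \epsilon$ on $U_0$.
\item[(iii)] The pair $(C,g)$ is an exact escape curve for $f_1$.
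\end{enumerate}
\end{prop}

In both cases (A) and (B), we will have $f_1 - f \in b^3 R$ for some $b$
vanishing at all critical points of $f$. This gives the congruence in (i), and so
preserves condition (c) of Definition~\ref{defn:escape}. It also shows that
$df_1|_C = g\vt_1$, where $\vt_1$ agrees with $\vt$ at the zeros of $b$ on $C$.

To achieve exactness we must solve $d\phi = g\, dh$ on $C$. For this we use the
classical Legendre transformation: the solutions correspond to the functions
$\psi$ for which $d\psi/dg$ is regular, by the formulas
\begin{equation} \label{eq:legendre}
\psi = gh - \phi, \qquad h = \frac{d\psi}{dg}.
\end{equation}

\subsection{Exactness in characteristic $p$}
\label{subsec:exactp}

\begin{proof}[Proof of Proposition~\ref{prop:exact} in case (B)]
Let $S \subset C$ be a finite set which contains the zeros of $g$ and of $dg$ and
meets every component. For each $s \in S$, we write down a formal solution of
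$d\phi_s = g\, dh_s$ with $dh_s(s) \neq 0$.
\begin{itemize}
\item
If $s \in Z$, put $t = g$ and write $f|_C = \sum a_i t^i$. Then $a_1 = 0$, and
$a_2 \neq 0$ because $\vtbar(s) \neq 0$. Put
\[
\phi_s = \sum_{i=0}^{p-1} a_i t^i, \qquad
h_s = \sum_{i=2}^{p-1} \frac{i}{i-1} a_i t^{i-1}.
\]
\item
If $s \notin Z$, there is a formal parameter $t$ at $s$ such that
$g = g(s) + t^e$ with $e \in \{1,2\}$. Put $h_s = t$ and
$\phi_s = g(s)t + t^{e+1}/(e+1)$. This makes sense because $p \geq 5$.
\end{itemize}
Choose $\psi \in \calO(C)$ congruent to $gh_s - \phi_s$ modulo $\idm_s^{p+2}$ for
all $s \in S$, and define $h$ and $\phi$ by \eqref{eq:legendre}. Then $h$ and
$\phi$ are regular on $C$, and they agree with $h_s$ and $\phi_s$ modulo
$\idm_s^p$. Hence $dh$ is nonzero at each point of $S$, and
$\phi - f|_C = g^p u_0$ for some $u_0 \in \calO(C)$.

We claim that $u_0$ has a lift $u \in R$ such that $\vt \wedge du|_C$ vanishes
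nowhere. Start with any lift, and add a general element of a finite dimensional
subspace of $I$ which generates $I/I^2$. At $x \in C$, the vanishing of
$\vt \wedge du$ is either impossible, or a condition whose codimension is the
rank of $N_x^\dual \to \Omega^1_X(x)/k\vt(x)$. This rank is $n-1 \geq 2$, except
at the finitely many zeros of $\vtbar$, where it is $n-2 \geq 1$. The claim
follows.

The ideal of $\Pi(df,du)$ now maps onto $g\calO(C)$, so it contains a lift $b$ of
$g$. After multiplying $b$ by $\chi$, we may assume that $b$ vanishes on $U_0$.
Put
\[
f_1 = f + b^p u, \qquad \mbox{so that} \qquad df_1 = df + b^p\, du.
\]
By Lemma~\ref{lem:estimate} with $a=1$ and $\eta=0$, all critical points of $f_1$
lie on $\{b=0\}$, where $df_1 = df$. This gives (i), and (ii) is clear. The
section $\vt_1 = \vt + g^{p-1} du|_C$ vanishes nowhere. Since $f_1|_C = \phi$, we
have $\vtbar_1 = dh$. This gives (iii).
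\end{proof}

\subsection{Exactness over $p$-adic fields}

In case (A), the exponent $q$ must be chosen after the polar scheme. We therefore
need solutions of $d\phi = g\, dh$ which agree with $f$ to order $q$ at finitely
many points, and whose size grows at most exponentially in $q$.

Embed $X$ into $\AAA^N$ so that $U$ lies in the closed unit polydisc. Let
$\|\cdot\|$ denote the quotient seminorms on $R$ and $\calO(C)$ induced by the
Gauss norm on $k[x_1,\dots,x_N]$. They are submultiplicative, and every
derivation of $R$ or $\calO(C)$ is bounded for them, as one sees by lifting it to
the polynomial ring. In particular, $|r|$ and $|dr|$ are bounded on $U$ by a
constant times $\|r\|$, for $r \in R$.

\begin{lemma} \label{lem:interp}
Let $b_0 \in R$ have a finite set $S$ of zeros on $C$, and suppose that $S$
contains the zeros of $dg$. Then there is a constant $c_1 \geq 1$ such that for
every $q \geq 2$, there exist $r_q \in R$ and $h_q \in \calO(C)$ with
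\[
\|r_q\| \leq c_1^q, \qquad
d\big((f + b_0^q r_q)|_C\big) = g\, dh_q, \qquad
dh_q(s) = \vtbar(s) \quad (s \in S).
\]
\end{lemma}
\begin{proof}
We work on $C$. Let $\calO_S$ be the product, over $s \in S$, of the rings of
convergent power series at $s$. Since $k$ has characteristic $0$, there exists
$h_S \in \calO_S$ with $dh_S = \vtbar$. Put $\psi_S = gh_S - f$, so that
$d\psi_S = h_S\, dg$. Write $\del = d/dg$, and choose $m \geq 0$ so that
$b_0^m \del$ is a regular vector field on $C$.

Let $v_1,\dots,v_l \in \calO(C)$ lift a basis of $\calO(C)/b_0 \calO(C)$. By
Weierstrass division, we can write $\psi_S = \sum_i a_i(b_0) v_i$, where each
$a_i$ is a power series in one variable with positive radius of convergence.
Define $\psi_q \in \calO(C)$ by discarding the terms of degree greater than $q+m$
from each $a_i$. Then $\|\psi_q\|$ grows at most exponentially in $q$, and
$\psi_q - \psi_S \in b_0^{q+m+1} \calO_S$.

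Put $h_q = \del \psi_q$ and $\phi_q = gh_q - \psi_q$. These functions are regular
away from $S$, and both $h_q - h_S$ and $\phi_q - f$ lie in $b_0^q \calO_S$.
Hence they are regular on $C$, we have $d\phi_q = g\, dh_q$, and
$dh_q = \vtbar$ at each point of $S$. Moreover $\phi_q = f + b_0^q \rho_q$ for
some $\rho_q \in \calO(C)$. The formula
\[
b_0^{q+m} \rho_q = g \cdot (b_0^m \del) \psi_q - b_0^m (\psi_q + f)
\]
shows that $\|b_0^{q+m} \rho_q\|$ grows at most exponentially in $q$.

The seminorm on $\calO(C)$ is induced by the residue norm on the affinoid algebra
of the intersection of $C^{\an}$ with the unit polydisc. On that algebra,
multiplication by $b_0$ is injective with closed image. By the open mapping
theorem, there is a constant $c$ such that $\|a\| \leq c\|b_0 a\|$ for all
$a \in \calO(C)$. Thus $\|\rho_q\|$ also grows at most exponentially, and we may
take for $r_q$ a lift of $\rho_q$ whose seminorm is at most $\|\rho_q\| + 1$.
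\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact} in case (A)]
On each component of $C$, pick a point where $g\vtbar \neq 0$. Choose $w \in I$
with $dw \neq 0$ at these points. Then $df \wedge dw \neq 0$ there, so no
component of $C$ lies in $\Pi(df,dw)$.

We can thus choose $b_0$ in the ideal of $\Pi(df,dw)$ whose set $S$ of zeros on
$C$ is finite, contains the zeros of $dg$, and contains on each component a point
where $\vtbar \neq 0$. Note that $Z \subseteq S$. Apply Lemma~\ref{lem:interp}.
Each $dh_q$ has finitely many zeros, none of which is a zero of $g$ or of $dg$.

Choose $\lambda \in k$ with $|\lambda| > c_1$. After replacing $\chi$ by a power,
we may assume that $b = \lambda \chi b_0$ satisfies $\sup_{U_0} |b| < 1$. For
$q \geq 3$ a power of $p$, put
\[
f_1 = f + b^q (w + \lambda^{-q} r_q).
\]
Then $f_1$ restricts to $f + b_0^q r_q$ on $C$, so $\vtbar_1 = dh_q$.

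The section $\vt_1$ is nonzero on $S$, where it agrees with $\vt$, and wherever
$dh_q \neq 0$. This leaves finitely many points of $C$, at which $b_0 \neq 0$.
Adding $r \in I$ to $r_q$ changes $df_1$ at these points by $b_0^q\, dr$, and does
not change $f_1|_C$. By adding a small $r$, we can ensure that $\vt_1$ vanishes
nowhere while retaining the bound $\|r_q\| \leq c_1^q$. Then (iii) holds.

Next, we have $df_1 = df + b^q\, dw + b^{q-1} \eta_q$, where
\[
\eta_q = b \lambda^{-q}\, dr_q + q (w + \lambda^{-q} r_q)\, db.
\]
As $q$ increases through the powers of $p$, both $|q|$ and $\|\lambda^{-q} r_q\|$
tend to $0$. Hence $\eta_q \to 0$ uniformly on $U$. Since $b$ and $w$ do not
depend on $q$, Lemma~\ref{lem:estimate} with $a=1$ shows that for $q$ large, all
critical points of $f_1$ in $U$ lie on $\{b=0\}$. There $df_1 = df$, which gives
(i). Finally, (ii) holds for $q$ large because $\sup_{U_0} |b| < 1$.
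\end{proof}

\subsection{Isolating the curve}

\begin{prop} \label{prop:isolate}
If the escape curve $(C,g)$ is exact, then there exists $h \in R$ such that
$dh|_C = \vt$ and $C$ is an open and closed subscheme of $\Pi(df,dh)$.
\end{prop}

We begin with some reductions. Lift a primitive of $\vtbar$ to an element $h$ of
$R$. Then $dh|_C - \vt$ is a section of $I/I^2$, so after correcting $h$ by an
element of $I$ we have $dh|_C = \vt$. Put $B = B_{dh}$.

Let $\iota: K \to N$ be the natural map, and let $T$ be the finite set of zeros
of $\vtbar$. Then $\iota$ is an isomorphism away from $T$, while at a point of
$T$ its kernel is the tangent line of $C$. The form
$\sigma = df - \tilde{g}\, dh$ satisfies $d\sigma = -d\tilde{g} \wedge dh$. Hence
for $v,w \in T_X|_C$,
\begin{equation} \label{eq:skew}
(\nabla_v \sigma)(w) - (\nabla_w \sigma)(v)
= d\tilde{g}(w) \vt(v) - d\tilde{g}(v) \vt(w).
\end{equation}
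In particular, $\Gamma = B(\iota\, \cdot, \cdot)$ is a symmetric form on $K$.

Since $2$ is invertible, any symmetric bilinear form $M$ on $N$ is the normal
Hessian of some $Q \in I^2$. Replacing $h$ by $h-Q$ preserves $dh|_C$, and
replaces $B$ and $\Gamma$ by
\[
B_M = B + gM(\cdot, \iota\, \cdot), \qquad
\Gamma_M = \Gamma + gM(\iota\, \cdot, \iota\, \cdot).
\]
By Lemma~\ref{lem:perfect}, it suffices to find $M$ with $\det B_M = \delta$. We
first do this locally. Write $\widehat{\calO}_s$ for the completed local ring of
$C$ at $s$.

\begin{lemma} \label{lem:local}
For each $s \in Z \cup T$, there is a symmetric form $M_s$ on
$N \otimes \widehat{\calO}_s$ with $\det B_{M_s} = \delta$.
\end{lemma}
\begin{proof}
Suppose first that $s \in Z$. Then $s \notin T$, so $\iota$ identifies $B$ with
the symmetric form $\Gamma$ near $s$. By Definition~\ref{defn:escape}(c), this
form is perfect and $\delta/\det B \equiv 1 \pmod{g}$. Diagonalize $B$ over
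$\widehat{\calO}_s$. Multiplying the first diagonal entry by $\delta/\det B$
changes it by a multiple of $g$, and so is achieved by some $M_s$.

Now suppose that $s \in T$, so that $g$ and $dg$ are nonzero at $s$. Choose a
basis $w_1,\dots,w_{n-1}$ of $K \otimes \widehat{\calO}_s$ such that
$\tau = w_{n-1}(s)$ is tangent to $C$. Put $v_i = \iota w_i$ for $i \leq n-2$,
and complete these to a basis of $N \otimes \widehat{\calO}_s$ with a vector
$v_{n-1}$. At $s$, the form $\vt$ factors through $N_s$; it kills
$v_1,\dots,v_{n-2}$ and hence does not kill $v_{n-1}$. Since
$\nabla_\tau \sigma = 0$, equation \eqref{eq:skew} gives
\[
B(v_i,\tau) = dg(\tau)\, \vt(v_i) \qquad \mbox{at $s$}.
\]
Thus in the matrix $(B_M(v_i,w_j))$, the last column at $s$ is independent of
$M$, and its only nonzero entry is the bottom one.

The upper left $(n-2) \times (n-2)$ block of this matrix is symmetric, and it is
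nonempty because $n \geq 3$. As $g$ is a unit, for each
$y \in \widehat{\calO}_s$ there is a unique $M$ with $M(v_{n-1},\cdot) = 0$ which
makes this block diagonal with entries $y,1,\dots,1$. The parameter $y$ occurs
only in the first row of $B_M$. Hence $\det B_M$ is an affine function of $y$.
The coefficient of $y$ reduces at $s$ to $B(v_{n-1},\tau)$, so it is a unit. We
can therefore choose $y$ to make the determinant equal to $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolate}]
Put $\Delta = \delta \cdot \det \iota$, a section of $\det(K)^{\otimes -2}$. As
$C$ is a smooth affine curve, we can write $K = \calO_C^{n-2} \oplus L$ with $L$
a line bundle, which is then identified with $\det K$. Let $\Gamma_0$ be the
orthogonal sum of the standard form on $\calO_C^{n-2}$ and the form $\Delta$ on
$L$. Its determinant is $\Delta$.

For $s \in Z \cup T$, the form $\Gamma_{M_s}$ also has determinant $\Delta$. Its
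rank at $s$ is at least $n-2$, because $B_{M_s}$ is perfect and $\iota$ has rank
at least $n-2$. All units of $\widehat{\calO}_s$ are squares, so $\Gamma_{M_s}$
has an orthogonal basis whose first $n-2$ members have length $1$. Rescaling the
last member, we obtain $A_s \in \SL(K \otimes \widehat{\calO}_s)$ with
$\Gamma_{M_s} = \Gamma_0(A_s\, \cdot, A_s\, \cdot)$.

Over a finite product of artinian local rings, the special linear group is
generated by elementary matrices. Elementary matrices for our decomposition of
$K$ into line bundles lift from any finite subscheme of $C$ to $C$. So there
exists $A \in \SL(K)$ agreeing with each $A_s$ to any prescribed order. Put
$\Gamma' = \Gamma_0(A\, \cdot, A\, \cdot)$ and
\[
M = g^{-1} (\Gamma' - \Gamma)(\iota^{-1} \cdot, \iota^{-1} \cdot).
\]
This symmetric form on $N$ is regular away from $Z \cup T$. If the order of
approximation is large enough, then $M - M_s$ is regular at each $s \in Z \cup T$,
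so $M$ is regular everywhere. Since $\Gamma_M = \Gamma'$, we have
$\det B_M \cdot \det \iota = \Delta$. Hence $\det B_M = \delta$, as desired.
\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
By Proposition~\ref{prop:exact}, we may assume that the escape curve is exact.
Choose $h$ as in Proposition~\ref{prop:isolate}, and write
$\Pi(df,dh) = C \sqcup C'$. Choose $b \in R$ restricting to $1$ on $C$ and to $0$
on the scheme $C'$. After multiplying $b$ by a power of $\chi$, we have
$\sup_{U_0} |b| < 1$. Put $u = h-f$, and for $q \geq 3$ a power of $p$, put
\[
F = f + b^q u, \qquad \mbox{so that} \qquad
dF = df + b^q\, du + b^{q-1} (qu\, db).
\]
For $q$ large, we have $|F-f| < \epsilon$ on $U_0$.

At any point $x$ with $b(x) = 0$, we have $F \equiv f \pmod{\idm_x^3}$. The
critical points of $f$ lie on $C \sqcup C'$, so those at which $b=0$ are exactly
those not on $C$. It remains to show that for $q$ large, $F$ has no critical
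point $x \in U$ with $b(x) \neq 0$.

Suppose that $x$ is such a point. In what follows, the constants $c,c',c''$ do
not depend on $q$ or $x$. The function $(1-b)b$ lies in the ideal of
$\Pi(df,du) = \Pi(df,dh)$. By Lemma~\ref{lem:estimate}, we have
$|1-b(x)| \leq c|q|$. For $q$ large, it follows that $|b(x)| = 1$ and
$|1 - b(x)^q| \leq c|q|$. Since
\[
dh = dF + (1-b^q)\, du - q b^{q-1} u\, db,
\]
we obtain $|dh| \leq c'|q|$ at $x$.

On the other hand, any zero of $dh$ lies on $C'$, because $dh|_C = \vt$ vanishes
nowhere. So $1-b$ and $dh$ have no common zero on $X$. By the Nullstellensatz,
$\max\{|1-b|, |dh|\} \geq c''$ on $U$ for some $c'' > 0$. This is a contradiction
once $|q|$ is small enough. (In case (B), we have $|q| = 0$ throughout.)
\end{proof}

\section{Removing critical points over $\CC_p$}
\label{sec:cp}

In this chapter $k = \CC_p$. We show that the obstruction to finding escape
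curves on an affinoid disappears over this field.

\subsection{Moving zero-cycles off an affinoid}

The following lemma is well known.

\begin{lemma} \label{lem:torsion}
Let $J$ be an abelian variety over $\CC_p$. Then the quotient of $J(\CC_p)$ by
any open subgroup is a torsion group.
\end{lemma}
\begin{proof}
By Raynaud's uniformization \cite[\S 1]{bl}, there is a smooth formal group
scheme $\mathcal{J}$ over $\calO_{\CC_p}$ whose generic fibre is an open subgroup
of $J^{\an}$, such that $J(\CC_p)/\mathcal{J}(\calO_{\CC_p})$ is the quotient of
$|\CC_p^\times|^r$ by a lattice of rank $r$. As $|\CC_p^\times| = p^{\QQ}$, this
quotient is torsion. The group $\mathcal{J}(\overline{\FF}_p)$ is also torsion.
So every point of $J(\CC_p)$ has a positive multiple $y$ in the kernel of
reduction. This kernel is the group of points of a formal Lie group, so
$p^\nu y \to 0$ as $\nu \to \infty$.
\end{proof}

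\begin{prop} \label{prop:move}
Let $H \subseteq \AAA^N$ be a smooth connected closed subvariety over $\CC_p$ of
dimension at least $2$. Let $U$ be the set of its points in the closed unit
polydisc. Then every class in $\CH_0(H)$ is represented by a reduced finite
subscheme disjoint from $U$.
\end{prop}
\begin{proof}
Let $G \subseteq \CH_0(H)$ be the subgroup generated by the points outside $U$.
If $Q$ is such a point, then $|x_i(Q)| > 1$ for some $i$. As $\dim H \geq 2$,
there is an integral closed curve through $Q$ in $H \cap \{x_i = x_i(Q)\}$, and
this curve is disjoint from $U$. Let $E$ be its normalization. The image of
$\Pic(E)$ in $\CH_0(H)$ is a subgroup of $G$ containing $[Q]$.

Since $E$ is a smooth affine curve, $\Pic(E)$ is a quotient of the group of
points of a Jacobian, and so is divisible. Moreover, each of its classes is
represented by a reduced effective divisor avoiding any given finite set. It
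follows that $G$ is divisible, and that each element of $G$ is represented by a
reduced finite subscheme disjoint from $U$. It remains to show that
$G = \CH_0(H)$.

Let $P$ be any point of $H$. Now let $E$ be the normalization of any integral
closed curve through $P$, and lift $P$ to $E$. Let $\overline{E}$ be the smooth
compactification of $E$, with genus $\gamma$ and Jacobian $J$. Some coordinate
function has a pole on $\overline{E}$. Hence the set $O$ of points of $E$ mapping
outside $U$ is nonempty and open for the $p$-adic topology. Fix $o \in O$.

The map $E^\gamma \to J$ sending $(y_i)$ to $\sum (y_i - o)$ is \'etale at some
point of the Zariski dense set $O^\gamma$. So the classes $y - o$ with $y \in O$
generate an open subgroup of $J(\CC_p)$. By Lemma~\ref{lem:torsion}, this
subgroup contains $m(P-o)$ for some $m > 0$. Hence $m[P] \in G$. Since $G$ is
divisible and $\CH_0(H)$ is torsion-free by Theorem~\ref{thm:murthy}(a), we
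conclude that $[P] \in G$.
\end{proof}

\subsection{Removing one critical point}

\begin{hypo} \label{hypo:pair}
Let $Y$ be a smooth affinoid over $\CC_p$ of pure dimension $n \geq 3$. Let $Y_0$
be an affinoid subdomain, possibly empty, such that $\calO(Y)$ is dense in
$\calO(Y_0)$.
\end{hypo}

\begin{prop} \label{prop:remove}
Under Hypothesis~\ref{hypo:pair}, let $f$ be a Morse function on $Y$ with
critical set $D$, and let $P \in D \setminus Y_0$. Then $f$ is a uniform limit on
$Y_0$ of Morse functions on $Y$ with critical set $D \setminus \{P\}$.
\end{prop}
\begin{proof}
Let $X = \Spec R \subseteq \AAA^N$ be a model of $Y$. We first construct a
hypersurface through $P$ which avoids $Y_0$. Choose $\kappa \in R$ such that
$\kappa(P) = 1$, $\kappa$ vanishes on $D \setminus \{P\}$, and $\Omega^n_X$ is
trivial on $\{\kappa \neq 0\}$. Since $P \notin Y_0$, the ideal $\idm_P$ of $R$
is dense in $\calO(Y_0)$. So there exists $e \in \idm_P$ with
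$\sup_{Y_0} |\kappa(1-e)| < 1$. Put
\[
\chi = \kappa(1 - e + \ell),
\]
where $\ell$ is a small general linear combination of the $x_i - x_i(P)$. Then
$\chi(P) = 1$ and $\sup_{Y_0} |\chi| < 1$.

The subscheme $\{\chi = 1\}$ lies in $\{\kappa \neq 0\}$, where it has the
equation $\ell = \kappa^{-1} - 1 + e$. It is smooth of dimension $n-1$: away from
$P$ this holds by Bertini's theorem, and at $P$ it holds because $d\ell(P)$ is
general. Let $H$ be its connected component containing $P$.

We next construct a curve in $H$. Since $\dim H \geq 2$,
Proposition~\ref{prop:move} gives a finite set $W \subset H \setminus Y$ with
$[P] + [W] = 0$ in $\CH_0(H)$. By Theorem~\ref{thm:murthy}(b), the ideal of
$\{P\} \cup W$ in $\calO(H)$ is generated by $n-1$ elements
$g_1,\dots,g_{n-2},g$. For general constants $c_i$, the equations $g_i = c_i g$
define a smooth curve in $H$. Indeed, where $g \neq 0$ they define a general
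fibre of the map $(g_i/g)_i$, and at the remaining points $g_1,\dots,g_{n-2},g$
are local coordinates.

Let $C$ be the connected component of this curve containing $P$. Its normal
bundle in $X$ is trivial, and so is $\Omega^n_X|_C$. Hence $\Lambda$ is trivial.
We also have $\chi|_C = 1$ and $C \cap D = \{P\}$.

The zeros of $g$ on $C$ are simple, and lie in $\{P\} \cup W$. For each
$Q \in W$, choose $i$ with $|x_i(Q)| > 1$, and invert $1 - x_i/x_i(Q)$ on $X$.
This gives another model of $Y$, on which $P$ is the only zero of $g|_C$. We pass
to this model. The curve $C$ remains connected, and $dg$ has finitely many zeros
on it.

Finally, we adjust $f$. By Lemma~\ref{lem:morse} applied with $Y_0 = Y$, we can
approximate $f$ on $Y$ by some $f' \in R$ whose differential vanishes on $D$. Add
to $f'$ a small general element of the space $V$ in the proof of that lemma. We
can then assume the following.
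\begin{itemize}
\item The form $df'$ has no zero on $C \setminus \{P\}$. (Vanishing at a given
point imposes $n \geq 2$ conditions.)
\item The form $d(f'|_C)$ has a simple zero at $P$, and is nonzero at the zeros
of $dg$.
\end{itemize}
By Lemma~\ref{lem:stable}, $f'$ is Morse on $Y$ with critical set $D$.

These two properties give (a) and (b) of Definition~\ref{defn:escape} for $(C,g)$
and $f'$. As $Z = \{P\}$ and $\delta_P(f') \neq 0$, we obtain (c) by multiplying a
trivialization of $\Lambda$ by a constant. Thus $(C,g)$ is an escape curve for
$f'$. Theorem~\ref{thm:cancel}, with $U$ and $U_0$ the sets of points of $Y$ and
$Y_0$, yields the desired functions.
\end{proof}

\begin{cor} \label{cor:extend}
Under Hypothesis~\ref{hypo:pair}, let $D \subset Y$ be finite, and let $f_0$ be a
Morse function on $Y_0$ with critical set $D \cap Y_0$. Then $f_0$ is a uniform
limit on $Y_0$ of Morse functions on $Y$ with critical set $D$.
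\end{cor}
\begin{proof}
By Lemma~\ref{lem:morse}, we can approximate $f_0$ by a Morse function on $Y$
whose critical set $D'$ is finite and contains $D$. If the approximation is close
enough, then $D' \cap Y_0 = D \cap Y_0$ by Lemma~\ref{lem:stable}. Now apply
Proposition~\ref{prop:remove} to each point of $D' \setminus D$ in turn.
\end{proof}

\section{Proofs of the main results}
\label{sec:final}

\subsection{Quasi-Stein spaces}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Fix $\epsilon > 0$. We construct inductively Morse functions $f_j$ on $Y_j$ with
critical set $D \cap Y_j$, and numbers
$\epsilon > \epsilon_0 > \epsilon_1 > \cdots > 0$.

Given $f_j$, choose $\epsilon_j < 2^{-j}$ smaller than the preceding numbers, and
so small that Lemma~\ref{lem:stable} applies to all functions within
$\epsilon_j$ of $f_j$ on $Y_j$. By Corollary~\ref{cor:extend}, there is a Morse
function $f_{j+1}$ on $Y_{j+1}$, with critical set $D \cap Y_{j+1}$, such that
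$|f_{j+1} - f_j| \leq \epsilon_j$ on $Y_j$.

The $f_j$ converge on each $Y_i$, and their limit is an analytic function $f$ on
$Y$. By the ultrametric inequality, $|f - f_j| \leq \epsilon_j$ on $Y_j$. By the
continuity of derivations, $df$ vanishes on $D$. Lemma~\ref{lem:stable} now shows
that $f$ is Morse on each $Y_j$, with critical set $D \cap Y_j$. Since
$|f - f_0| < \epsilon$ on $Y_0$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Apply Theorem~\ref{thm:runge} with $Y_0$ and $D$ both empty.
\end{proof}

\subsection{Affinoids and affine varieties}

\begin{proof}[Proof of Theorem~\ref{thm:affinoid}]
The differential of a noncritical function is a nowhere vanishing $1$-form.
Conversely, suppose that $Y$ carries a nowhere vanishing $1$-form, and let
$X = \Spec R$ be a model of $Y$. The coefficients of the form generate the unit
ideal of $\calO(Y)$, and this persists under small perturbations. So there is an
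algebraic $1$-form $\theta$ on $X$ with no zero on $Y$.

The ideal of the zero scheme of $\theta$ is then dense in $\calO(Y)$. It
therefore contains an element $e$ with $|e-1| < 1$ on $Y$. After inverting $e$,
we may assume that $\theta$ vanishes nowhere on $X$. By
Proposition~\ref{prop:generic}, some $f \in R$ has an escape curve containing all
of its critical points. Theorem~\ref{thm:cancel}, with $U$ the set of points of
$Y$ and $U_0$ empty, produces a function with no critical point on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
A morphism $X \to \AAA^1_k$ is smooth if and only if it is a noncritical
function, so (a) implies (b). Conditions (b) and (c) are equivalent by
Theorem~\ref{thm:murthy}(c).

Now assume (b), and give $k$ the trivial absolute value. By
Proposition~\ref{prop:generic}, some $f \in \calO(X)$ has an escape curve
containing all of its critical points. The set $U = X(k)$ is bounded, so
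Theorem~\ref{thm:cancel} produces a regular function with no critical point on
$X$. This proves (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{abh}
S. Abhyankar, Coverings of algebraic curves,
\textit{Amer. J. Math.} \textbf{79} (1957), 825--856.

\bibitem{bms}
S. Bloch, M.P. Murthy, and L. Szpiro, Zero cycles and the number of generators
of an ideal, \textit{M\'em. Soc. Math. France (N.S.)} \textbf{38} (1989), 51--74.

\bibitem{bgr}
S. Bosch, U. G\"untzer, and R. Remmert, \textit{Non-Archimedean Analysis},
Springer-Verlag, 1984.

\bibitem{bl}
S. Bosch and W. L\"utkebohmert, Degenerating abelian varieties,
\textit{Topology} \textbf{30} (1991), 653--698.

\bibitem{elkik}
R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien,
\textit{Ann. Sci. \'Ecole Norm. Sup. (4)} \textbf{6} (1973), 553--603.

\bibitem{for1}
F. Forstneri\v{c}, Noncritical holomorphic functions on Stein manifolds,
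\textit{Acta Math.} \textbf{191} (2003), 143--189.

\bibitem{for2}
F. Forstneri\v{c}, Noncritical holomorphic functions on Stein spaces,
\textit{J. Eur. Math. Soc.} \textbf{18} (2016), 2511--2543.

\bibitem{fo}
F. Forstneri\v{c} and T. Ohsawa, Gunning-Narasimhan's theorem with a growth
condition, \textit{J. Geom. Anal.} \textbf{23} (2013), 1078--1084.

\bibitem{gromov}
M. Gromov, \textit{Partial Differential Relations}, Springer-Verlag, 1986.

\bibitem{gn}
R.C. Gunning and R. Narasimhan, Immersion of open Riemann surfaces,
\textit{Math. Ann.} \textbf{174} (1967), 103--108.

\bibitem{ked}
K.S. Kedlaya, More \'etale covers of affine spaces in positive characteristic,
\textit{J. Algebraic Geom.} \textbf{14} (2005), 187--192.

\bibitem{kiehl}
R. Kiehl, Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie,
\textit{Invent. Math.} \textbf{2} (1967), 256--273.

\bibitem{krishna}
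A. Krishna, Murthy's conjecture on 0-cycles,
\textit{Invent. Math.} \textbf{217} (2019), 549--602.

\bibitem{murthy}
M.P. Murthy, Zero cycles and projective modules,
\textit{Ann. of Math. (2)} \textbf{140} (1994), 405--434.

\bibitem{ms}
M.P. Murthy and R.G. Swan, Vector bundles over affine surfaces,
\textit{Invent. Math.} \textbf{36} (1976), 125--165.

\bibitem{poonen}
B. Poonen, Bertini theorems over finite fields,
\textit{Ann. of Math. (2)} \textbf{160} (2004), 1099--1127.

\bibitem{temkin}
M. Temkin, Altered local uniformization of Berkovich spaces,
\textit{Israel J. Math.} \textbf{221} (2017), 585--603.

\end{thebibliography}

\end{document}
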